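\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Int}{Int}

\title[Existence of Levi-flat CR structures]{Existence of Levi-flat CR structures on closed manifolds in every positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32V05, 57R30, 57R32}

\begin{document}

\begin{abstract}
Thurston's theorems reduce the existence of a foliation on a closed manifold to homotopy theory. We prove that asking for complex leaves creates no further obstruction. An almost CR structure of positive codimension on a closed manifold (coorientable if the codimension is one) is homotopic to a smooth Levi-flat CR structure if and only if its underlying plane field is homotopic to a foliation. In particular, every almost contact structure on a closed connected manifold of dimension at least five is homotopic to a Levi-flat CR structure, and we may ask all the leaves to be dense. Some examples are given at the end.
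\end{abstract}

\maketitle

\section{Introduction.}

Between 1974 and 1976, W. Thurston showed that the existence of foliations on closed manifolds is a problem in homotopy theory (\cite{Th1}, \cite{Th2}). Every hyperplane field is homotopic to a foliation, and so is a plane field of higher codimension as soon as its normal bundle is that of a Haefliger structure. No such statement has been available for foliations whose leaves are complex manifolds, that is for Levi-flat CR structures. Their uniformization and their moduli have been studied (see \cite{Me2}, \cite{Me3}, \cite{MV2}), but on a small supply of examples. A basic question is which closed manifolds carry such a structure at all.\smallskip

The purpose of this paper is to answer it. An \emph{almost CR structure} of codimension $q$ on a manifold $M$ of dimension $2n+q$ is a subbundle $\xi\subset TM$ of rank $2n$ with a complex structure $J$. It is a \emph{Levi-flat CR structure} if $\xi$ is tangent to a foliation and $J$ is integrable on every leaf. It is an \emph{almost contact structure} if $q=1$ and $\xi$ is cooriented. All objects are $C^\infty$.

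\begin{theorem}\label{main}
Let $(\xi,J)$ be an almost CR structure of codimension $q\geq 1$ on a closed manifold. If $q=1$, assume that $\xi$ is coorientable. Then $(\xi,J)$ is homotopic to a Levi-flat CR structure if and only if $\xi$ is homotopic to the tangent bundle of a foliation.
\end{theorem}

In codimension one the condition always holds, and we obtain more.

\begin{theorem}\label{mainone}
Every almost contact structure on a closed connected manifold of dimension at least five is homotopic to a Levi-flat CR structure all of whose leaves are dense.
\end{theorem}

Two limitations are unavoidable. Firstly, the foliation must be allowed to change: Lawson's foliation of $\Sp^5$ has leafwise almost complex structures, none of which is integrable \cite{MV2}. Secondly, the structures cannot always be real analytic, since a closed simply connected manifold has no analytic foliation of codimension one by a theorem of Haefliger. We say nothing about the case $q=0$, nor about embeddings into complex manifolds.\smallskip

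The closest earlier results are the following. L. Meersseman and A. Verjovsky \cite{MV1} constructed an exotic foliation by complex surfaces on a $5$-manifold. That manifold turned out not to be the sphere, a case recorded as open in \cite[\S 7.2]{Mi}. On open manifolds, Haefliger's method gives complex structures under restrictions on the homology or on the dimension (\cite{La}, \cite{Ad}, \cite{Sa}). H. Jacobowitz and P. Landweber \cite{JL} extended it to CR structures, not necessarily Levi-flat, under a homological assumption which excludes closed manifolds when $n>1$. Existence theorems for foliations with conformal symplectic leaves are proved in \cite{BM} and \cite{GT}.\smallskip

Our proof has a geometric part and a homotopical part. In the first one, we make the structure integrable outside holes taken from a finite universal list, and then fill the holes with copies of themselves. The idea of a finite list, and the periodic pattern used to obtain it, are adapted from the work of M. Borman, Y. Eliashberg and E. Murphy \cite{BEM} on contact structures. Prolonging holes along transversals goes back to Thurston \cite{Th2}. The filling is inspired by Hirsch's foliation \cite{Hi} and by Kuperberg's self-insertion \cite{Ku}, and relies on G. Meigniez's minimal foliations \cite{Mg1}. In the second part, we show that the obstruction coming from the relevant Haefliger space always vanishes. We use the fibrewise stable homotopy theory of \cite{KW} and \cite{BG}, together with the linear foliations of \cite{LV} and \cite{Me1}.\smallskip

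Section \ref{prelim} gathers the results that we quote and section \ref{outline} explains the strategy. Holes are defined in section \ref{holes}. The finiteness statement, Theorem \ref{finite}, is proved in section \ref{prooffinite}, and the filling is done in section \ref{filling}. Sections \ref{connect} and \ref{lifting} contain the homotopical part. The two parts are put together in section \ref{proofs}, and section \ref{examples} gives examples.

\section{Notations and preliminaries.}\label{prelim}

\subsection{General notations}
For $n\leq1$, every leafwise almost complex structure is integrable and Theorem \ref{main} is obvious. So we assume $n\geq 2$. We set $d=2n$ and identify $\R^d$ with $\C^n$. We denote by $D_r$ the closed disk of radius $r$ in $\R^q$.

A Levi-flat CR structure has charts $(z,t)$ in $\C^n\times\R^q$ in which $z$ is a holomorphic coordinate on the leaves \cite{Ni}. A smooth map to $\C^n$ is \emph{CR} if it is holomorphic on the leaves. A function on a foliated manifold is \emph{basic} if it is locally constant on the leaves. A \emph{transversal} is a $q$-dimensional submanifold transverse to the leaves. A codimension zero embedding of a product $B\times T$ is \emph{foliated} if it sends each $B\times\{t\}$ onto a domain of a leaf. When we deform a plane field, we carry along its complex structure or its trivialization.

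\subsection{Haefliger structures}
Let $\Gamma_{n,q}$ be the \'etale groupoid of germs of diffeomorphisms of $\C^n\times \R^q$ of the form
$$
(z,t)\longmapsto (f(z,t),h(t)),\qquad f\text{ holomorphic in }z.
$$
We write $\Gamma_q$ for $\Gamma_{0,q}$. Sending such a germ to $(h,\partial f/\partial z)$ defines a map
\begin{equation}\label{classmap}
B\Gamma_{n,q}\longrightarrow B\Gamma_q\times B\GL_n(\C).
\end{equation}
So a $\Gamma_{n,q}$-structure has an underlying $\Gamma_q$-structure and a \emph{complex bundle} of rank $n$, which is a subbundle of its normal bundle. Up to homotopy, a $\Gamma_{n,q}$-structure on a manifold is induced by a smooth map to a manifold $Y$, its \emph{graph}, endowed with a foliation transversely modeled on $\Gamma_{n,q}$ \cite{Hae}. We denote by $N_Y$ the normal bundle of this foliation.

\subsection{Flexibility theorems}
We use the following three results.

\begin{theorem}[\cite{Gr}, \cite{EM}]\label{hprinciple}
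Consider a formal solution of an open first order differential relation.
\begin{enumerate}
\item[(i)] Given a polyhedron of positive codimension, we can make the solution holonomic near a $C^0$-small isotopic deformation of this polyhedron, by a homotopy which is $C^0$-small on the underlying map.
\item[(ii)] If the relation is ample, the solution is homotopic to a holonomic one.
\item[(iii)] The same is true if the source has no compact component and the relation is invariant under its diffeomorphisms.
\end{enumerate}
In (i) and (ii), the homotopy may be taken constant on a closed set near which the solution is already holonomic.
\end{theorem}

\begin{theorem}[\cite{Th1}, see also \cite{Mg2}]\label{thurston}
Let $q\geq2$. Let $\Delta$ be a compact manifold, $t:\Delta\to\R^q$ a smooth map, and $\omega:T\Delta\to\R^q$ a fibrewise surjective $1$-form equal to $dt$ near $\partial\Delta$. Then $\ker\omega$ is homotopic to a foliation, relatively to a neighborhood of $\partial\Delta$.
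\end{theorem}

\begin{theorem}[{\cite[Theorem A]{Mg1}}]\label{meigniez}
On a closed connected manifold of dimension at least four, every cooriented hyperplane field is homotopic to a foliation all of whose leaves are dense.
\end{theorem}

\subsection{Positive paths}
Let $\F$ be cooriented of codimension one. A path is \emph{positive} if it is positively transverse to $\F$. A concatenation of positive paths and leafwise paths, with at least one of the first kind, is homotopic with fixed endpoints to a positive path. The next lemma is classical.

\begin{lemma}\label{novikov}
If the manifold is connected and every leaf meets a null-homotopic positive loop, then every path is homotopic with fixed endpoints to a positive one.
\end{lemma}

\begin{proof}
In the universal covering, write $x\prec y$ if there is a positive path from $x$ to $y$. This relation is open and transitive. By hypothesis it is reflexive. So $x\prec y\prec x$ is an equivalence relation with open classes, and there is a single class.
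\end{proof}

\section{Outline of the paper.}\label{outline}

The simplest way to put a complex structure on the leaves of a foliation is to immerse them into $\C^n$. On a closed manifold this is impossible, by the maximum principle. Theorem \ref{finite} says that it can be done outside some boxes, the holes, and that up to translations and homotheties of $\C^n$ only finitely many types of holes are needed. A hole can be prolonged along any transversal through it. When the transversal is closed, we get a tube $B\times T$ on which the almost CR structure is a product.\smallskip

To fill a tube, we apply Theorem \ref{finite} again inside it. This creates new holes, but no new types. We string together all the new holes of a given type, and glue the boundary of the resulting long hole to the inner side of a copy of the same type prepared in advance. Each leaf then runs through infinitely many rescaled copies of the holes. Stringing the holes in the right homotopy class ensures that neither the manifold nor the homotopy class of the structure has changed. This is Theorem \ref{fill}.\smallskip

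These constructions are local in the target. To globalize them we need a $\Gamma_{n,q}$-structure whose complex bundle is $(\xi,J)$, and Theorem \ref{lift} says that there always is one. For $q\geq2$ the dependence on $t$ is essential, because the rational Chern ring of a $\Gamma_{n,0}$-structure vanishes above degree $2n$ \cite{Bo}. We first show that \eqref{classmap} is connected enough for the lifting problem to be stable. It then suffices to solve it over some manifold mapping to $M$ by a normal map of degree one. We construct such a manifold by bordism, and the Haefliger structure on it by means of logarithmic $1$-forms.

\section{Holes and tubes.}\label{holes}

Let $\F$ be a foliation of dimension $d$ and codimension $q\geq1$ on a manifold $M$. A \emph{formal immersion} is a pair $(f,F)$, where $f:M\to\C^n$ is smooth and $F:T\F\to\C^n$ is a real isomorphism on each fibre. It induces the almost CR structure $(T\F,F^{-1}iF)$. It is \emph{holonomic} where $F$ is the leafwise differential of $f$; the induced structure is Levi-flat on any open set where this holds. A \emph{dilation} $h(z)=\lambda z+b$, with $\lambda>0$, acts by $h\circ(f,F)=(h\circ f,\lambda F)$ and does not change the induced structure.

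\begin{definition}
A \emph{model} consists of two convex bodies $B\subset\Int\hat B$ of $\C^n$, with $0\in\Int B$, and of a smooth path $(g_\tau)_{\tau\in[0,1]}$ of formal immersions of $\C^n$ (a single leaf) such that
\begin{enumerate}
\item[(i)] $g_0$ is the identity, and all the $g_\tau$ are the identity outside a fixed compact subset of $\Int\hat B$;
\item[(ii)] $g:=g_1$ is holonomic outside a compact subset of $\Int B$.
\end{enumerate}
\end{definition}

Shrinking $B$ and $\hat B$ slightly, we may assume that they are smooth balls whenever convenient.

\begin{definition}\label{holedef}
A \emph{hole of type $g$} of $(f,F)$ is a foliated embedding $e:\hat B\times D_2\to M$ such that, for some smooth family of dilations $h_t$, the pull-back $e^*(f,F)$ is
\begin{enumerate}
\item[(i)] equal to $h_t\circ g$ on $B\times D_1$;
\item[(ii)] holonomic on $(\hat B\setminus \Int B)\times D_1$;
\item[(iii)] equal to $h_t\circ g_{\tau(t)}$ on the \emph{collar} $\hat B\times(D_2\setminus\Int D_1)$, where $\tau$ is $1$ near $\partial D_1$ and $0$ near $\partial D_2$.
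\end{enumerate}
Its \emph{core} is $e(\{0\}\times D_2)$. A \emph{tube of type $g$} along a transversal $T$ is a foliated embedding $e:B\times T\to M$ with $e(0,t)=t$ and $e^*(f,F)=h_t\circ g$.
\end{definition}

\begin{theorem}\label{finite}
There is a finite list of models, depending only on $n$, with the following property. If a formal immersion of a foliated manifold without boundary is holonomic outside a compact set, then a compactly supported homotopy makes it holonomic outside finitely many disjoint holes whose types belong to the list.
\end{theorem}

The proof is postponed to section \ref{prooffinite}. The collar of a hole is there to make the next lemma true.

\begin{lemma}\label{join}
Let $(f,F)$ be holonomic outside finitely many disjoint holes. Let $T$ be a transversal, closed as a subset, which contains the cores of some holes of the same type $g$ and is otherwise disjoint from the holes. Then a homotopy supported in a small neighborhood of $T$ and of these holes makes $(f,F)$ holonomic outside the other holes and a tube of type $g$ along $T$.
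\end{lemma}

\begin{proof}
Let $T'$ be obtained from $T$ by removing the disks $e(\{0\}\times\Int D_1)$. Let $\bar f$ be equal to $h_t$ on the collars of our holes and to $f$ outside the holes. It is a leafwise immersion near $T'$. Hence $z=\bar f-\bar f(t)$ is a coordinate on a small plaque through each $t\in T'$. On the collars and near $T'$, our formal immersion reads
$$
\bar f(t)+\lambda(t)\,g_{\tau(t)}\bigl(z/\lambda(t)\bigr),
$$
where $\lambda$ is the ratio of $h_t$ on the collars. Outside the collars, $\tau=0$ and $\lambda>0$ is arbitrary. First decrease $\lambda$, keeping it fixed near the spheres $\partial D_1$, until the sets $\{z\in\lambda(t)\hat B\}$ form an embedded neighborhood of $T'$ which avoids the other holes and the parts $\hat B\times\Int D_1$ of ours. Then increase $\tau$ to $1$. The tube is given by $z\in\lambda(t)B$ over $T'$, and by the sets $e(B\times D_1)$.
\end{proof}

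\section{Proof of Theorem \ref{finite}.}\label{prooffinite}

We first confine the non-holonomic set to slabs in which $f$ is a graph of bounded slope. We then treat each slab with a periodic pattern.

\subsection{Reduction to slabs}
Apply Theorem \ref{hprinciple}(i) to the codimension one skeleton of a fine triangulation. The non-holonomic set then lies in a compact subset of a finite union of disjoint open cells, each contained in a foliated chart. So we may assume that $M$ is open in $\R^{d-1}\times\R\times\R^q$, with coordinates $(x,s,t)$, and foliated by the levels of $t$.

Call \emph{slices} the levels of $(s,t)$. The relation ``$\partial_xf$ has rank $d-1$'' is open and ample, since each column of $\partial_xf$ has to avoid a subspace of codimension two. By Theorem \ref{hprinciple}(ii), we may assume that $F=df$ on the slices. The slices are then immersed hypersurfaces of $\R^d$, cooriented by $F(\partial_s)$. We call \emph{positive} the vectors which point to the chosen side. For fixed $f$, the possible $F$ form a convex set, and we may take $F$ holonomic wherever $\partial_sf$ is positive.

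Near any point, there is a signed permutation $\kappa$ of the coordinates of $\R^d$, and there are coordinates $(y,s,t)$ with the same $s$ and $t$, such that
\begin{equation}\label{graph}
f=\kappa\bigl(y,u(y,s,t)\bigr),\qquad |\partial_yu|<d,
\end{equation}
and such that $v=\kappa(0,1)$ is positive. Indeed, take for $v$ a signed basis vector closest to the positive unit normal. Cover the non-holonomic set by the interiors of finitely many boxes $Q_i\times I_i\times D^i$ in such coordinates, where $Q_i$ is a cube, $I_i$ an interval and $D^i$ a disk. Let $v_i$ be the corresponding vectors. Choose functions $\rho_i\geq0$, supported in the interiors of the boxes, so large that $\partial_sf+\sum\rho_iv_i$ is positive everywhere. Choose disjoint closed intervals $J_i\subset(0,1)$, and $1$-periodic functions $\psi_i$ such that $\psi_i'=1$ near the complement of $\Int J_i+\Z$. Set
$$
f_N=f+\frac1N\sum_i\rho_i\,\psi_i(Ns)\,v_i .
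$$
As $N\to\infty$, the maps $f_N$ and $\partial_xf_N$ tend uniformly to $f$ and $\partial_xf$. So for large $N$, the slices remain immersed during the linear homotopy from $f$ to $f_N$. Moreover $f_N$ satisfies \eqref{graph} on the boxes, after a small change of the coordinates $y$. Since
$$
\partial_sf_N=\partial_sf+\sum_i\rho_i\,\psi_i'(Ns)\,v_i+O(1/N),
$$
this vector is positive outside a compact subset of the interiors of the \emph{slabs}
$$
Q_i\times N^{-1}(J_i+j)\times D^i,\qquad j\in\Z,\quad N^{-1}(J_i+j)\subset I_i .
$$
These slabs are disjoint, because their $s$-intervals are.

We are thus reduced to a single slab $Q\times[0,1]\times D$. By convexity, and leaving $\kappa$ aside, we may assume that on this slab
\begin{equation}\label{pair}
f=(y,u),\qquad F=\begin{pmatrix}\mathrm{Id}&0\\ \partial_yu&c\end{pmatrix},\qquad c>0 .
\end{equation}
Such pairs $(u,c)$ form a convex set, and $(u,c)$ is holonomic where $c=\partial_su$. Our pair is holonomic near the boundary of the slab. It is enough to find another one, equal to it near the boundary, and holonomic outside disjoint holes.

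\subsection{The models}
Let $\phi\geq0$ be a function supported in $(-1,1)^{d-1}$ such that $\sum_{k\in\Z^{d-1}}\phi(y-k)=1$. Number from $1$ to $\ell=5^{d-1}$ the classes of $\Z^{d-1}$ modulo $5$, and call them \emph{colours}. Let $\Phi_j(y)$ be the sum of the $\phi(y-k)$ over all $k$ of colour at most $j$. Thus $\Phi_0=0$ and $\Phi_\ell=1$. Set
$$
R=3d^2,\quad A=(\ell+1)(2R+3)+1,\quad H=A+2,\quad C=2(\ell+1)(H+R),
$$
$$
B=[-1,1]^d,\qquad \hat B=[-2,2]^{d-1}\times[-H,H].
$$
For each colour $j$, take $k$ of this colour and choose a function $u_j(y,s)$ such that
\begin{equation}\label{uj}
u_j(y,-1)=-A\Phi_{j-1}(y+k)-1,\qquad u_j(y,1)=-A\Phi_{j}(y+k)+1
\end{equation}
for $y\in[-1,1]^{d-1}$. We require that $u_j=s$ outside a compact subset of $\Int\hat B$, and that $\partial_su_j>0$ outside a compact subset of $\Int B$. This is possible because $H>A+1$ and because $\Phi_{j-1}(y+k)=\Phi_j(y+k)$ near the boundary of $[-1,1]^{d-1}$. Choose $c_j>0$ equal to $\partial_su_j$ outside a compact subset of $\Int B$. Through \eqref{pair}, the segment from the pair $(s,1)$ to the pair $(u_j,c_j)$ is a model. \emph{Our list consists of these $\ell$ models and of their conjugates by the signed permutations $\kappa$.}

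\subsection{An elementary step}
Say that a function $b$ on $Q\times D$ is \emph{elementary} if $b\geq-1$, and if there is a smaller concentric product $Q'\times D'$ such that $b>C$ on its boundary and $b>0$ outside it.

\begin{lemma}\label{step}
Let $b$ be elementary and let $r>0$ be small enough, depending only on $b$. For any function $w$ on $Q\times D$ with $|\partial_yw|<d$, there is a pair $(u,c)$ on $Q\times[0,1]\times D$, holonomic outside finitely many disjoint interior holes, with $u=w$ for $s=0$ and $u=w+rb$ for $s=1$. The germs of $u$ along $s=0$ and $s=1$ may be prescribed, provided they have these values and satisfy $\partial_su>0$.
\end{lemma}

\begin{proof}
Choose a disk $D''$ slightly larger than $D'$ such that $b>C$ on $Q'\times(D''\setminus\Int D')$, and identify $(D'',D')$ with $(D_2,D_1)$. Set $\gamma=(b+A)/(\ell+1)$, so that $\gamma\geq2R+3$. For each $k\in\Z^{d-1}$ with $rk\in Q'$, of colour $j$, embed $\hat B\times D_2$ into the slab by
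$$
e_k(y',s',t)=\Bigl(r(k+y'),\ \frac{j+s'/(3H)}{\ell+1},\ t\Bigr).
$$
The images are disjoint. On $e_k(B\times D_1)$, we prescribe
\begin{equation}\label{prescribe}
u\circ e_k=w(rk,t)+r\bigl(j\gamma(rk,t)+u_j(y',s')\bigr).
\end{equation}
On the collar, we prescribe the same formula with $u_j$ replaced by $(1-\tau(t))s'+\tau(t)u_j$, where $\tau$ is as in Definition \ref{holedef}. We prescribe $c$ accordingly. Then $f\circ e_k$ is the composition of the model with a dilation of ratio $r$, as required in that definition.

It remains to extend $u$ with $\partial_su>0$. The same formulas define $u$ near the prescribed set, and give a holonomic pair near its boundary. Local extensions can be patched by a partition of unity in $(y,t)$. So we only have to check that, on each line $\{y\}\times[0,1]\times\{t\}$, the prescribed values increase across each gap between two prescribed segments.

Measure these values by $(u-w(y,t))/r$ and write $\gamma=\gamma(y,t)$. The values at $s=0$ and $s=1$ are $0$ and $(\ell+1)\gamma-A$. Replacing $rk$ by $y$ in the first two terms of \eqref{prescribe} causes an error at most $2d\sqrt{d-1}+O(r)$, which is less than $R$. For $r$ small, each line falls into one of three cases.

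If $b(y,t)>C$, then $\gamma>2(H+R)$. The values at both ends of a segment of colour $j$ are within $H+R$ of $j\gamma$. This also holds for $s=0$ and $s=1$, counted as colours $0$ and $\ell+1$. So the values increase across the gaps.

If the line meets no prescribed box and $b(y,t)>0$, there is nothing to check.

In the last case, $t\in\Int D'$, and $rk\in Q'$ for every $k$ with $\phi(y/r-k)\neq0$. Let $j<j'$ be consecutive colours met by the line, including $0$ and $\ell+1$. The colours in between do not contribute at $y/r$, so $\Phi_{j'-1}(y/r)=\Phi_j(y/r)$. By \eqref{uj}, the increase across the gap is at least $\gamma-2-2R>0$.
\end{proof}

\subsection{End of the proof}
Let $w_0$ and $w_1$ be the values at $s=0$ and $s=1$ of the function $u$ of our slab. The function $\beta=w_1-w_0$ is positive near $\partial(Q\times D)$. We claim that it is a finite sum of positive multiples of elementary functions.

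Choose $\epsilon>0$ and concentric products $K_0\Subset K_1\Subset\cdots$ in the interior of $Q\times D$, such that $\beta\geq2\epsilon$ outside $K_0$. Let $\chi_j$ take values in $[0,1]$, be equal to $1$ on $K_j$ and have support in $\Int K_{j+1}$. Set $a_j=(\max|\beta|+2\epsilon)(C/(C+1))^j$ and choose $p$ with $a_p<\epsilon$. Then $\beta_*=\beta+a_0\chi_0-a_p\chi_p$ is positive, and $\beta$ is the sum of the functions
$$
\beta_j=a_{j+1}\chi_{j+1}-a_j\chi_j+\beta_*/p,\qquad 0\leq j<p .
$$
Since $a_{j+1}=C(a_j-a_{j+1})$, the function $\beta_j/(a_j-a_{j+1})$ is elementary, with $Q'\times D'=K_{j+1}$. This proves the claim.

Now go from $w_0$ to $w_1$ by adding successively $\beta_0/N,\dots,\beta_{p-1}/N$, and by repeating this $N$ times. The intermediate functions are within $O(1/N)$ of the segment $[w_0,w_1]$ in the $C^1$ norm. So for large $N$ they satisfy $|\partial_yw|<d$, and Lemma \ref{step} applies to every step. Stack the $Np$ pairs obtained in this way, choosing the germs so that they fit with each other and with the original pair along $s=0$ and $s=1$. Near $\partial(Q\times D)$, interpolate with the original pair by a cut-off function of $(y,t)$. This ends the proof of Theorem \ref{finite}.\qed

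\section{Filling the tubes.}\label{filling}

In this section, $q=1$.

\begin{theorem}\label{fill}
Let $g$ be a model. The almost CR structure induced by $g$ on $B\times\Sp^1$, foliated by the factor $B$, is homotopic relatively to a neighborhood of the boundary to a Levi-flat CR structure each leaf of which meets the boundary.
\end{theorem}

We first need an auxiliary foliation.

\begin{lemma}\label{aux}
There is a cooriented foliation $\mathcal M$ on $B\times\Sp^1$ with dense leaves and with a null-homotopic positive loop in the interior. It is the product foliation near the boundary, and it is homotopic to the product foliation as a plane field, relatively to a neighborhood of the boundary.
\end{lemma}

\begin{proof}
By Theorem \ref{meigniez}, the product foliation of $\Sp^d\times\Sp^1$ is homotopic to a foliation with dense leaves. Let $L$ be a leaf and $\sigma$ an embedded positive arc. For $x\in L\cap\sigma$, go from a fixed point of $L\cap\sigma$ to $x$ inside $L$ and come back along $\sigma$. Let $c(x)\in\Z$ be the class of this loop. As $L\cap\sigma$ is dense in $\sigma$, the function $c$ is not strictly monotone. So there are points $x<y<z$ such that the product of $c(x)-c(y)$ and $c(y)-c(z)$ is not positive. Each of these two integers is the class of a loop through $y$ made of a positive arc and of a leafwise path. Some nonempty product of positive powers of these loops is therefore null-homotopic, and it yields a null-homotopic positive loop $\gamma$.

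Every leaf meets $\gamma$. By Lemma \ref{novikov} and general position, there is an embedded positive loop, disjoint from $\gamma$, which is isotopic to $\{*\}\times\Sp^1$. After an isotopy, our foliation is thus the product one on $B'\times\Sp^1$, for a small ball $B'\subset\Sp^d$. Since $\pi_1(\Sp^d)=\pi_2(\Sp^d)=0$, the homotopy of plane fields can be made constant on $B'\times\Sp^1$. Remove the interior of a thinner product. The leaves lose only disjoint balls, so they remain connected and dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
Set $V=\Int B\times\Sp^1$. Let $g^1,\dots,g^p$ be the list of Theorem \ref{finite}, and let $B_i\subset\hat B_i$ be the balls of $g^i$.\smallskip

\emph{Step 1: preparation.} The model $g$ is holonomic near $\partial B$. There we embed disjoint copies of $\hat B_1,\dots,\hat B_p$ into $\Int B$, in such a way that $g$ is a dilation $h_i$ on $\hat B_i$. We choose one more ball $B_0$ disjoint from them. On $\hat B_i\times\Sp^1$, deform $h_i$ into $h_i\circ g^i$ along the path of the model. Next, on $B_i\times\Sp^1$ for $0\leq i\leq p$, deform the product foliation into $\mathcal M$, keeping $f$ and carrying $F$ along. Finally, apply Theorem \ref{finite} in the complement of the shells $(\hat B_i\setminus\Int B_i)\times\Sp^1$, $i\geq1$.

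We get a foliation and a formal immersion on $V$. The latter is equal to $h_i\circ g^i$ near the $i$-th shell and is holonomic outside finitely many holes, which are disjoint from the shells.\smallskip

\emph{Step 2: cutting.} Fix a closed arc $I\subset\Sp^1$ and identify $\Int I$ with $\R$. For $1\leq i\leq p$, set $S_i=\partial B_i\times I$. To $V\setminus\bigcup S_i$, glue a \emph{new} copy of $\Int\hat B_i\times\R$ for each $i$, by the identity of $(\Int\hat B_i\setminus B_i)\times\R$. The result is a connected Hausdorff manifold $\Omega$ without boundary. In other words, the outer side of $S_i$ has been capped off by a new copy of $B_i\times\R$, whereas the inner side is left open. Let
$$
e_i:B_i\times\R\longrightarrow\Omega
$$
be the inclusion of this new copy. We endow it with the product foliation and with $h_i\circ g^i$. So $\Omega$ has a foliation $\F$ and a formal immersion $(f,F)$, holonomic outside the holes and the properly embedded tubes $e_i$.

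Every leaf of $\F$ contains a leaf of one of the copies of $\mathcal M$ placed in the sets $\Int B_i\times\Sp^1\subset\Omega$. Hence Lemma \ref{novikov} applies to $\Omega$. Observe also that every leaf reaches the part of $\Omega$ near $\partial B\times\Sp^1$, since the leaves of $\mathcal M$ leave $B_i\times\Sp^1$ through $\partial B_i\times(\Sp^1\setminus I)$.\smallskip

\emph{Step 3: stringing the holes.} On the copy of $\Int\hat B_i\times\R$, replace $g^i$ by $g^i_{\tau(t)}$, where $\tau$ is $0$ on an interval and $1$ outside a compact set. This splits the tube $e_i$ into two half-infinite holes. By Lemma \ref{novikov}, there is a positive line $T_i$ which follows the core of the lower half, then the cores of all the holes of type $g^i$, and then the core of the upper half. Choosing the last connecting arc suitably, we make $T_i$ homotopic to $e_i(\{0\}\times\R)$ with compact support. By general position, the lines $T_i$ are embedded and disjoint. A leafwise isotopy, radial around the cores, pushes the connecting arcs out of the holes.

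Lemma \ref{join}, whose proof applies equally to half-infinite holes, now gives a formal immersion $(f',F')$ of $\F$. It is homotopic to $(f,F)$ with compact support, and holonomic outside disjoint tubes
$$
e_i':B_i\times\R\longrightarrow\Omega
$$
of type $g^i$ along the $T_i$. These tubes coincide with the $e_i$ outside a compact set.\smallskip

\emph{Step 4: isotopy.} Extend $F$ to a parallelization $\Phi:T\Omega\to\C^n\times\R$ which respects the coorientation. Any parallelization defines an almost CR structure, by pull-back of $\C^n\times\{0\}$. The two maps $e_i'^*F'$ and $e_i^*F$ differ by a positive factor. So, after multiplying $F'$ by a positive function, we can extend it to a parallelization $\Phi'$, homotopic to $\Phi$ with compact support, such that
\begin{equation}\label{same}
e_i'^*\Phi'=e_i^*\Phi\qquad\text{for all }i.
\end{equation}

As $\dim\Omega\geq5$, homotopic arcs are isotopic. Hence there is a diffeomorphism $\Psi$, isotopic to the identity with compact support, such that $\Psi\circ e_i=e_i'$ on $\{0\}\times\R$ for all $i$. The normal framings given by $\Psi\circ e_i$ and $e'_i$ differ by a loop in $\GL^+_d(\R)$. By \eqref{same}, and because $\Psi^*\Phi'$ is homotopic to $\Phi$ with compact support, this loop is null-homotopic in $\GL^+_{d+1}(\R)$. So it is null-homotopic in $\GL^+_d(\R)$. By uniqueness of tubular neighborhoods, we may therefore assume that $\Psi\circ e_i=e_i'$ everywhere.

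Now $\Psi^*\Phi'$ is equal to $\Phi$ on the tubes $e_i$, and it is homotopic to $\Phi$ with compact support. The restriction of this homotopy to a tube defines an element of $\pi_2(\GL^+_{d+1}(\R))=0$. So the homotopy can be made constant on the tubes $e_i$.\smallskip

\emph{Step 5: gluing back.} Remove the tubes $e_i$ from $\Omega$ and put back the sets $S_i$. We recover $V$. The homotopy of step 4 is constant on the tubes $e_i$ and outside a compact subset of $\Omega$. So it is constant along the outer side of $S_i$, on a neighborhood of the inner side of $S_i$ and of $\partial S_i$, and near $\partial B\times\Sp^1$. Hence it defines a homotopy of parallelizations of $V$ with compact support. Its end $\Psi^*\Phi'$ is smooth across $S_i$, because from both sides it agrees to infinite order with $\Phi$.

The structure defined by $\Phi'$ is Levi-flat outside the tubes $e_i'$. So the structure defined by $\Psi^*\Phi'$ is Levi-flat on $V\setminus\bigcup S_i$, and thus on $V$. Each of its leaves contains the image by $\Psi^{-1}$ of a leaf of $\F$ deprived of disjoint balls. By step 2, it reaches the boundary.
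\end{proof}

\section{Connectivity of the classifying map.}\label{connect}

For $q=0$, the homotopy fibre of \eqref{classmap} is $n$-connected by the theorem of Landweber and Adachi (\cite{La}, \cite{Ad}). We adapt their method to $q\geq1$.

\begin{proposition}\label{connectivity}
For $q\geq1$, the homotopy fibre of \eqref{classmap} is $(n+q-1)$-connected.
\end{proposition}

We need two analytic facts. Firstly, a smooth function on a totally real submanifold is a $C^1$ limit, on compact sets, of functions holomorphic near these sets, and these sets have a basis of Stein neighborhoods (\cite{HW}, \cite{RS}). Secondly, for a smooth family of complex structures on a compact strictly pseudoconvex Stein domain, the Bergman projection of a smooth function depends smoothly on the parameter (\cite{Ham}, see also \cite[\S7.2]{Wa}). So a function holomorphic near this domain for one value of the parameter extends to a CR function for the nearby values.

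\begin{proof}
Let $G\subset\Gamma_{n,q}$ be the groupoid of germs with $h=\mathrm{Id}$. For a space $U$ \'etale over $\R^q$, let $G_U$ be its pull-back to $\C^n\times U$. We claim that
\begin{equation}\label{local}
BG_U\longrightarrow U\times B\GL_n(\C)
\end{equation}
is an $(n+q)$-connected map.

Assume first that $U$ is a convex open subset of $\R^q$. A map from $\Sp^k$, $k<n+q$, to the homotopy fibre of \eqref{local} is a $G_U$-structure on $\Sp^k$ with a trivialization of its complex bundle $E$. Its graph $Y$ has a global basic submersion $t:Y\to U$, and $N_Y\simeq\C^n\times\R^q$. On the open parallelizable manifold $S=\Sp^k\times\R^{n+q-k}$, consider the following conditions on a map $(h,\varphi):S\to Y\times\R^n$.
\begin{enumerate}
\item[(a)] $(\varphi,t\circ h)$ is a local diffeomorphism to $\R^n\times\R^q$.
\item[(b)] $dh$ induces an isomorphism from $\ker d(t\circ h)\otimes\C$ to $E$.
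\end{enumerate}
This relation is open and invariant under diffeomorphisms. Each formal solution trivializes $E$, through the complexification of $d\varphi$. The inclusion of $TS=\R^n\times\R^q$ into $\C^n\times\R^q$ is a formal solution inducing the given trivialization. By Theorem \ref{hprinciple}(iii), we may assume that it is holonomic.

Extend $h$ to a map transverse to the foliation of $Y$, defined on a manifold $N\supset S$ of dimension $2n+q$. Then $t:N\to U$ is a smooth family of complex manifolds $N_t$, in which $S\cap N_t$ is totally real of maximal dimension. For each $t_0$, approximate $\varphi$ on $S\cap N_{t_0}$ by a map holomorphic near the compact set $\Sp^k\cap N_{t_0}$, and extend it to a CR map for $t$ close to $t_0$. A partition of unity in $t$ gives a CR map $z$ to $\C^n$, defined near $\Sp^k$, whose leafwise differential along $\Sp^k$ is close to the complexification of $d\varphi$. Thus our framed structure is homotopic to the one pulled back by $(z,t)$ from the contractible space $\C^n\times U$. The claim follows for convex $U$.

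If a map over $U\cup U'$ is $(n+q)$-connected over the open sets $U$, $U'$ and $U\cap U'$, then it is $(n+q)$-connected. The property also passes to directed unions. So the claim holds for all open subsets of $\R^q$, and then for all \'etale spaces $U$.

Finally, each germ of $\Gamma_{n,q}$ is in a unique way the product of a germ of $G$ and of a germ $\mathrm{Id}\times h$. Hence the nerve of $\Gamma_{n,q}$ is the diagonal of the bisimplicial space whose $p$-th row is the nerve of $G_{U_p}$, where $U_p$ is the space of composable $p$-tuples in $\Gamma_q$. The map \eqref{classmap} is the realization of the maps \eqref{local} for $U=U_p$. It is therefore $(n+q)$-connected.
\end{proof}

\section{The lifting theorem.}\label{lifting}

\begin{theorem}\label{lift}
Let $M$ be a closed connected manifold of dimension $m$, with a foliation $\F$ of codimension $q$ and a complex vector bundle $E$ of rank $n$. Assume that either $q\geq1$ and $m=2n+q$, or $q=0$ and $m=2n+1$. Then $M$ has a $\Gamma_{n,q}$-structure whose complex bundle is isomorphic to $E$ and whose underlying $\Gamma_q$-structure is homotopic to $\F$.
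\end{theorem}

\subsection{Reduction to bordism}
Let $\mathcal E\to M$ be the fibration induced from \eqref{classmap} by $(\F,E)$. We look for a section. By section \ref{connect}, the fibre is $r$-connected for some $r$ with $m\leq2r+1$.

For a space $Z$ over $M$, let $\mathcal N(Z)$ be the bordism group of closed $m$-manifolds $M'\to Z$ endowed with a stable isomorphism between $TM'$ and the pull-back of $TM$. We have $\mathcal N(Z)\otimes\Q=H_m(Z;\Q)$. Here and below, homology is twisted by the orientation system of $M$. By Poincar\'e duality \cite[\S4]{KW}, $\mathcal N(Z)$ is also the group of homotopy classes of sections of the fibrewise suspension spectrum of $Z_+$. In particular, $\mathcal N(M)$ is the stable cohomotopy ring $\pi^0_s(M)$, and the image of $\mathcal N(Z)$ in it is an ideal.

By \cite[\S3]{KW}, a fibration with $r$-connected fibre over a complex of dimension at most $2r+1$ has a section if and only if its stable cohomotopy Euler class vanishes. This class is the image of $1\in\pi_s^0(M)$ in the fibrewise cofibre of $\mathcal E_+\to M_+$. So it suffices to show that the image of $\mathcal N(\mathcal E)$ contains a unit.

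Let $\mathrm{Fl}\to M$ be the bundle of unordered orthogonal splittings of $E$ into lines. Its fibre is the quotient of $U(n)$ by the normalizer of the maximal torus, and has Euler characteristic one. The Becker--Gottlieb transfer \cite{BG} is thus an element of $\mathcal N(\mathrm{Fl})$ whose image in $\pi_s^0(M)$ has degree one. This image is a unit, as the elements of degree zero are nilpotent. Let $M_0\to\mathrm{Fl}$ represent the transfer. \emph{It remains to show that $M_0\to M$ is bordant to a map $M'\to M$ which lifts to $\mathcal E$.}

\subsection{Line bundles and residues}
On a principal covering $\tilde M_0\to M_0$ with group the symmetric group $\Sn$, we have $E=L_1\oplus\dots\oplus L_n$. Set $x_i=c_1(L_i)$. Let $\Lambda$ be a wedge of $2$-spheres indexed by $\Sn$, on which $\Sn$ acts by left translation of the indices. Set
$$
\tilde W=\tilde M_0\times\Lambda^m,\qquad W=\tilde W/\Sn .
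$$
We embed $M_0$ into $W$ by means of the base point of $\Lambda^m$. Over any space mapping to $W$, we work equivariantly on the induced covering.

For $\pi\in\Sn$ and $1\leq j\leq m$, project $\tilde W$ onto the sphere of index $\pi$ in the $j$-th factor. Let $L_{\pi,j,\pm}$ be the pull-back of $\mathcal O(\pm1)$, and set
$$
u_{\pi,j}=c_1(L_{\pi,j,+}),\qquad y_i=\sum_{j}\ \sum_{\pi(1)=i}u_{\pi,j}.
$$
We now have line bundles $L_\alpha$, where $\alpha$ runs over the set $\mathcal I$ formed by the integers $1,\dots,n$ and the triples $(\pi,j,\pm)$. Their sum descends to a bundle $V$ on $W$. The permutation representation $\C^{\mathcal I}$ gives a flat bundle $P=P_0\oplus P_1$, where $P_0$ corresponds to the first $n$ indices.

Call a subset of $\mathcal I$ \emph{admissible} if it has at most $n$ elements and contains, for each $j$, at most one triple $(\pi,j,\pm)$. Let $V^\circ\subset V$ be the open set of vectors $z$ for which $\{\alpha\mid z_\alpha=0\}$ is admissible. It is a fibre bundle over $W$.

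Let $(\varepsilon_i)$ be the standard basis of $\C^n$. Given vectors $a_j^\pm\in\C^n$, define \emph{residues} by $a_i=\varepsilon_i$ and $a_{\pi,j,\pm}=\pi\cdot a^\pm_j$. Let $\mathcal A$ be the set of choices for which the residues indexed by any admissible subset are linearly independent. Each of these conditions involves, for each $j$, only one of $a_j^+$ and $a_j^-$. Hence $\mathcal A$ is Zariski open, and it meets every affine subspace on which the differences $a_j^+-a_j^-$ are prescribed. In particular it is nonempty and connected.

An element $a\in\mathcal A$ is a flat projection $P\to P_0$. It defines the class
$$
\theta(a)=\sum_{\alpha}c_1(L_\alpha)\,a_\alpha\in H^2(W;P_0).
$$
For every integer $l\neq0$, we may choose $a$ with $a_j^+-a_j^-=-\varepsilon_1/l$ for all $j$, and then
\begin{equation}\label{theta}
\theta(a)=-\frac1l\sum_i(y_i-lx_i)\,\varepsilon_i .
\end{equation}
For $z\in V^\circ$, the map
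$$
\iota_z:\ker a\longrightarrow V,\qquad (h_\alpha)\longmapsto(h_\alpha z_\alpha)
$$
is injective. Its cokernel is a bundle $E'$ of rank $n$ on $V^\circ$. Since $\mathcal A$ is connected, the isomorphism class of $E'$ does not depend on $a$.

\begin{lemma}\label{sectionlemma}
Let $X\to W$ be a map.
\begin{enumerate}
\item[(i)] Suppose that $X$ is obtained from $M_0\subset W$ by attaching cells of dimension at most $2n$. Then the map has a lift to $V^\circ$ along which $E'\simeq E$.
\item[(ii)] Suppose that $X$ is a manifold of dimension $2n+1$. Then the map has a lift to $V^\circ$ along which $E'\simeq E$ over the $2n$-skeleton.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth sections $z^\pm$ of $\mathcal O(\pm1)$ on $\Sp^2$, which have no common zero and do not vanish at the base point. Together with $z_1=\dots=z_n=0$, they give a section $z$ of $V$. For each $j$, at most one of its coordinates $z_{\pi,j,\pm}$ vanishes at any given point, and this is an open condition. Over $M_0$, the section takes values in $V^\circ$. The set where $n+1$ coordinates vanish has real codimension $2n+2$. So in both cases a small perturbation of $z$ over $X$, relative to $M_0$ in case (i), takes values in $V^\circ$.

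Trivialize $\mathcal O(1)\oplus\mathcal O(-1)$ in such a way that the frame at the base point is $(z^+,z^-)$. This identifies $V$ with $E\oplus P_1$. The projection $\ker a\to P_1$ is then an injection $\iota:\ker a\to V$ with cokernel $E$, and $\iota=\iota_z$ over $M_0$. The space of linear injections of corank $n$ is $2n$-connected. So $\iota_z$ is homotopic to $\iota$ over the cells of dimension at most $2n$.
\end{proof}

\subsection{Killing the class $\theta$}

\begin{lemma}\label{kill}
The class $[M_0]\in\mathcal N(W)$ is represented by a manifold $M_1$ such that, on each component of $M_1$, the class $\theta(a)$ vanishes for some $a\in\mathcal A$.
\end{lemma}

\begin{proof}
The products $u_{\pi_1,j_1}\cdots u_{\pi_r,j_r}$ with distinct $j_1,\dots,j_r$ form a basis of $H^{2r}(\Lambda^m;\Q)$. Define a linear map $\sigma$ from $H^*(\Lambda^m;\Q)$ to the polynomials in $x_1,\dots,x_n$ by
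$$
\sigma(u_{\pi_1,j_1}\cdots u_{\pi_r,j_r})=\frac{(m-r)!}{m!\,((n-1)!)^r}\ x_{\pi_1(1)}\cdots x_{\pi_r(1)} .
$$
Multiplying this basis element by $y_i$ gives a sum of $(m-r)(n-1)!$ basis elements. It follows that
\begin{equation}\label{linear}
\sigma(y_ib)=x_i\,\sigma(b)\qquad\text{for }\deg b<2m .
\end{equation}
Define $\tilde v_r\in H_m(\tilde W;\Q)$ as follows. Its value on $\omega\otimes b$ is $\int_{\tilde M_0}\omega\,\sigma(b)$ if $\deg b=2r$, and $0$ otherwise. Let $v_r\in H_m(W;\Q)$ be the image of $\tilde v_r/n!$. Then $v_0$ is the homology class of $M_0$.

For an integer $l\neq0$, let $Z_l\to W$ be the fibration with fibre $K(\Q^n,1)$ which kills the twisted class $\sum(y_i-lx_i)\varepsilon_i$. We claim that $\sum_rl^rv_r$ comes from $H_m(Z_l;\Q)$. Represent the $x_i$ by closed forms. The real cohomology of the covering $\tilde Z_l$ is computed by the complex
$$
\Omega^*(\tilde M_0)\otimes H^*(\Lambda^m)\otimes{\textstyle\bigwedge}(\eta_1,\dots,\eta_n),\qquad d\eta_i=y_i-lx_i ,
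$$
where the forms on $\tilde M_0$ are twisted by the orientation system. Send $\omega\otimes b$ to $l^r\omega\,\sigma(b)$ when $\deg b=2r$, and send to zero the terms containing some $\eta_i$. By \eqref{linear}, and since forms of degree greater than $m$ vanish, this is a chain map to $\Omega^*(\tilde M_0)$. Composed with integration, it is a cycle of $\tilde Z_l$ over $\sum l^r\tilde v_r$. This proves the claim over $\R$, hence over $\Q$.

The reduced integral homology of $K(\Q^n,1)$ consists of $\Q$-vector spaces. So does that of the pair $(W,Z_l)$, and therefore $\mathcal N(W,Z_l)=H_m(W,Z_l;\Q)$. Consequently, an element of $\mathcal N(W)$ comes from $\mathcal N(Z_l)$ as soon as its rational homology class comes from $Z_l$.

Choose an integer $l_0>0$ such that, for $1\leq r\leq m$, the class $l_0^rv_r$ is that of an element $\hat v_r\in\mathcal N(W)$. For each integer $h>0$, the element
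$$
w(h)=[M_0]+\sum_{r=1}^mh^r\hat v_r
$$
comes from $\mathcal N(Z_{hl_0})$. By \eqref{theta}, it is represented by a manifold on which some $\theta(a)$ vanishes. As $w$ is a polynomial of degree at most $m$, we have
$$
[M_0]=w(0)=\sum_{h=1}^{m+1}(-1)^{h+1}\binom{m+1}{h}w(h).\qedhere
$$
\end{proof}

\subsection{Logarithmic foliations}
The next lemma is a version with parameters of the linear foliations of \cite{LV} and \cite{Me1}.

\begin{lemma}\label{log}
Let $U\to W$ be a map from a manifold with a foliation $\mathcal G$ of codimension $q$, and let $a:U\to\mathcal A$ be basic. Let $\Theta$ be the $P$-valued curvature form of some connections on the $L_\alpha$. Assume that the restriction of $a(\Theta)$ to the leaves is the leafwise differential of a smooth $P_0$-valued $1$-form. Then the pull-back $V^\circ_U$ of $V^\circ$ has a $\Gamma_{n,q}$-structure, with complex bundle $E'$, whose underlying $\Gamma_q$-structure is the pull-back of $\mathcal G$.
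\end{lemma}

\begin{proof}
Recall that $a$ is the identity on $P_0$. Subtracting the given $1$-form from the connections of $L_1,\dots,L_n$, we may assume that $a(\Theta)$ vanishes on the leaves. Over a foliated chart with transverse coordinate $t$, trivialize the $L_\alpha$ and let $\omega$ be the $\C^{\mathcal I}$-valued connection form. Then $a(\omega)$ is leafwise closed. Changing the frames of $L_1,\dots,L_n$, we may assume that it vanishes on the leaves.

The group $\exp\ker a(t)\subset(\C^*)^{\mathcal I}$ acts locally freely on the fibre of $V^\circ$, because $\iota_z$ is injective. Its orbits form a holomorphic foliation of codimension $n$, which depends smoothly on $t$ and has normal bundle $E'$. Let $\zeta(z,t)$ be local submersions to $\C^n$, holomorphic in $z$, which define it. The maps $(\zeta,t)$ give a $\Gamma_{n,q}$-structure on $V_U^\circ$ over the chart.

Up to the action of $\Sn$, two such trivializations differ locally by $z\mapsto\exp(\gamma)z$, where $\gamma$ is a $\C^{\mathcal I}$-valued function on $U$ and $a(\gamma)$ is basic. So $\gamma$ is the sum of a function of $t$ and of a function with values in $\ker a(t)$. The first term changes $(\zeta,t)$ by an element of $\Gamma_{n,q}$, and the second one preserves each orbit. Hence the local structures fit together.
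\end{proof}

\subsection{End of the proof}
Let $M_1$ be given by Lemma \ref{kill}. Choose a smooth path $\mathbf a:\R\to\mathcal A$ and a locally constant function $\tau_0$ on $M_1$ such that $\theta(\mathbf a(\tau_0))=0$ on $M_1$.\smallskip

Assume first that $q=0$. By Lemmas \ref{log} and \ref{sectionlemma}(ii), $M_1$ has a $\Gamma_{n,0}$-structure whose complex bundle is isomorphic to $E$ over the $2n$-skeleton. On each top cell, the two bundles differ by an element of $\pi_{2n+1}(BU(n))$. This group is generated by the pull-back of $T\mathbb P^n$ under the Hopf map, which comes from $B\Gamma_{n,0}$. So we can correct the structure inside the top cells, and $M'=M_1$ lifts to $\mathcal E$.\smallskip

Assume now that $q\geq1$. Let $C\to W$ be a bordism from $M_0$ to $M_1$. Order the handles of a decomposition of $C$ by index, and let $M'$ be the level between the handles of index $2n$ and those of index $2n+1$. It is bordant to $M_0$. By Lemma \ref{sectionlemma}(i), the map $M'\to W$ has a lift to $V^\circ$ along which $E'\simeq E$. Seen from $M_1$, the handles above $M'$ have index at most $m+1-(2n+1)=q$. So, up to homotopy, $M'\to C$ factors through a complex obtained from $M_1$ by attaching cells of dimension at most $q$.

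Add open collars to $C$, and let $\hat C$ be a tubular neighborhood of the graph of $C\to M$ in $C\times M$. It retracts onto $C$, so it maps to $W$. It also submerses onto $M$, and we let $\mathcal G$ be the pull-back of $\F$. Let $U_1$ be a tubular neighborhood of $M_1$ in $\hat C$, to which we extend $\tau_0$. By Thurston's jiggling lemma \cite{Th1}, a compact neighborhood of the bordism has an arbitrarily fine triangulation in general position with respect to $\mathcal G$. Its $q$-skeleton $K$ meets each compact plaque in a finite set. Let $X_1\subset U_1$ be a subcomplex containing $M_1$, and set $X=X_1\cup K$. By cellular approximation, $M'\to\hat C$ is homotopic to a map into $X$.

We observe that there are many basic functions near $X$. Each point of $K\setminus X_1$ has arbitrarily small foliated neighborhoods $B\times D$ which avoid $X_1$ and such that $\partial B\times D$ avoids $K$. A bump function of $D$, extended by zero outside $B\times D$, is smooth and basic near $X$. Let $O$ be any neighborhood of $X_1$. Finitely many such functions $\chi_i$, one of which is equal to $1$ near each point of $K\setminus O$, give a basic partition of unity near $X$:
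$$
\rho_0=\prod_i(1-\chi_i),\qquad\rho_i=\chi_i\prod_{j<i}(1-\chi_j).
$$
Here $\rho_0$ is supported in $O$ and equal to $1$ near $X_1$, and the other $\rho_i$ are supported in small foliated charts.

Apply this first with $O=U_1$, and set $a=\mathbf a(\rho_0\tau_0)$. This map is basic near $X$. Near $X_1$ it is equal to $\mathbf a(\tau_0)$, so $a(\Theta)$ is exact on some neighborhood $O'$ of $X_1$. On a small foliated chart, $a(\Theta)$ has the leafwise primitive $a(\omega)$, where $\omega$ is the connection form. A second basic partition of unity, with $O=O'$, patches these primitives. So Lemma \ref{log} applies on a neighborhood $U$ of $X$.

Deform $M'\to\hat C$ into $U$, and carry along its lift to $V^\circ$. We get a map $M'\to V^\circ_U$. It induces on $M'$ a $\Gamma_{n,q}$-structure whose complex bundle is $E$ and whose underlying $\Gamma_q$-structure is homotopic to the pull-back of $\F$. So $M'\to M$ lifts to $\mathcal E$, and Theorem \ref{lift} is proved.\qed

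\section{Proof of Theorems \ref{main} and \ref{mainone}.}\label{proofs}

We begin with the common step.

\begin{lemma}\label{remove}
Let $(\xi,J)$ be an almost CR structure with $\xi$ tangent to a foliation. Let $H$ be a hole of a formal immersion $(f,F)$ which is defined near $H$, induces $J$ there and is holonomic outside $H$. Let $T$ be a transversal meeting $H$ exactly along its core, diffeomorphic to $\Sp^1$ if $q=1$ and to $\Sp^1\times\Sp^{q-1}$ if $q\geq2$. Assume that $J$ is integrable near $T\setminus H$ and that $\xi|_T$ is a trivial complex bundle. Then a homotopy supported in an arbitrarily small neighborhood of $H\cup T$ makes the structure Levi-flat on this neighborhood.
\end{lemma}

\begin{proof}
Since the core is a disk, $F$ extends to a complex trivialization of $\xi|_T$. Extend also $f$ from the core to $T$. Near each point of $T\setminus H$, there is a CR map to $\C^n$ with these values and this leafwise differential along $T$. Take a tubular neighborhood of $T$ whose fibres are plaques, and patch these maps with $f$ by a partition of unity on $T$. We obtain a formal immersion near $H\cup T$, which induces $J$ and is holonomic outside $H$. By Lemma \ref{join}, we may replace $H$ with a tube $B\times T$, on which the almost CR structure is the one induced by the model. We fill it by Theorem \ref{fill}, taking the product with $\Sp^{q-1}$ if $q\geq2$.
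\end{proof}

\subsection{Codimension one}
We prove Theorem \ref{mainone}, which implies Theorem \ref{main} for $q=1$. By Theorem \ref{meigniez}, we may assume that $\xi$ is tangent to a foliation $\F$ with dense leaves. Apply Theorem \ref{lift} to $E=(\xi,J)$ and to the foliation of codimension zero. We get a $\Gamma_{n,0}$-structure with graph $f:M\to Y$, and a complex isomorphism $F:\xi\to f^*N_Y$. This is a formal solution of the open relation ``the leaves of $\F$ are sent transversely to the foliation of $Y$''.

Take a triangulation so fine that $f$ sends each simplex into a foliated chart of $Y$. By Theorem \ref{hprinciple}(i), we may assume that $(f,F)$ is holonomic, hence $J$ integrable, outside a compact subset of the union of the open top cells. On each of these cells, composing with the chart gives a formal immersion into $\C^n$ which induces $J$. By Theorem \ref{finite}, we may assume that $J$ is integrable outside finitely many disjoint holes.

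As the leaves are dense, the core of each hole extends to a positive loop. As in step 3 of section \ref{filling}, these loops can be taken embedded, disjoint, and disjoint from the holes except along the cores. Complex bundles over a circle are trivial, so Lemma \ref{remove} removes all the holes.

The foliation has been changed only inside finitely many disjoint tubes. Let $M^\circ$ be their complement. The leaves of $\F|_{M^\circ}$ are dense in $M^\circ$, and by Theorem \ref{fill} each new leaf contains one of them. So the closure of any new leaf is a saturated set containing $M^\circ$, and is therefore equal to $M$.\qed

\subsection{Higher codimension}
Let $q\geq2$. The condition of Theorem \ref{main} is clearly necessary. Conversely, we may assume that $M$ is connected and that $\xi$ is tangent to a foliation. Theorem \ref{lift} gives a $\Gamma_{n,q}$-structure with graph $f:M\to Y$, and an isomorphism $F:TM\to f^*N_Y$ which sends $(\xi,J)$ onto its complex bundle. By Theorem \ref{hprinciple}(i), we may assume that $F$ is induced by $df$ outside a compact subset of the interiors of finitely many disjoint balls $\Delta$, each of which is sent into a foliated chart. Outside this compact set, the structure is Levi-flat.

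On $\Delta$, write $f=(z,t)$ and $F=(F_z,F_t)$ in the chart. By Theorem \ref{thurston}, we may deform $\xi=\ker F_t$ into a foliation, relatively to a neighborhood of $\partial\Delta$. Carrying $F_z$ along, we get a formal immersion $(z,F_z)$ which induces $J$ and is holonomic near $\partial\Delta$. By Theorem \ref{finite}, we may assume that $J$ is integrable outside finitely many disjoint holes.

Let $H=\hat B\times D_2$ be one of them. It lies in a slightly larger foliated box, disjoint from the other holes, which we write $\hat B^+\times D_4$ after a radial change of the coordinate $t$. It remains to create in this box the transversal required by Lemma \ref{remove}. We use a plug in the manner of \cite{Wi}. Inside $(\hat B^+\setminus\hat B)\times D_4$, choose a CR chart $\{|\zeta|\leq2\}\times D_4$, and write $\zeta=e^\rho p$ with $p\in\Sp^{d-1}$.

Any nonsingular vector field $X$ on $\R\times D_4$ defines a Levi-flat CR structure on $\Sp^{d-1}\times\R\times D_4$. Its CR charts are $(e^{\rho'}p,t')$, where $(\rho',t')$ are local coordinates in which $X=\partial_{\rho'}$. For $X=\partial_\rho$ we recover the given structure. Embed a solid torus $\Sp^1\times D_1$ into $\{\rho\leq0\}\times\Int D_4$, in such a way that its boundary $\Sigma\simeq\Sp^1\times\Sp^{q-1}$ meets $\{\rho=0\}$ exactly along $\{0\}\times D_3$. The hypersurface $\Sigma$ is connected, and its Gauss map has degree $\chi(\Sp^1\times D_1)=0$. So this map is homotopic to the constant $\partial_\rho$, relatively to $\{0\}\times D_3$. Hence $\partial_\rho$ is homotopic, through nonsingular fields and with compact support in $\{\rho<0\}\times\Int D_4$, to a field $X$ transverse to $\Sigma$. We perform the corresponding homotopy of Levi-flat CR structures. It is supported in $\{0<|\zeta|<1\}\times\Int D_4$.

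Now $\{p\}\times\Sigma$ is a closed transversal, for any $p\in\Sp^{d-1}$. It consists of a part contained in $\{|\zeta|<1\}$, and of a section over $D_3$ of the bundle obtained from $\hat B^+\times D_4$ by removing $\{|\zeta|<1\}$. The fibres of this bundle are connected. So we can change the section over $\Int D_3$ to make it equal to the core of $H$ over $D_2$. The resulting transversal $T$ meets $H$ exactly along its core. Moreover $\xi|_T$ is trivial, because $T$ lies in a contractible box. Lemma \ref{remove} removes the hole, and Theorem \ref{main} is proved.\qed

\section{Examples.}\label{examples}

\subsection{Hypersurface type}
By Theorem \ref{mainone}, every closed connected manifold of dimension at least five with a cooriented contact structure has a foliation by complex manifolds with dense leaves, homotopic to the contact structure. This includes the spheres. In particular, Novikov's compact leaf theorem has no analogue for Levi-flat CR manifolds of higher dimension.

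In dimension five, the homotopy groups $\pi_3$ and $\pi_4$ of $SO(5)/U(2)=\mathbb P^3$ vanish. So the only obstruction to an almost contact structure is the integral Stiefel--Whitney class $W_3$. Hence a closed orientable $5$-manifold has a smooth foliation by complex surfaces if and only if $W_3=0$.

\subsection{Fibrations}
Let $X$ be a closed almost complex manifold and $N$ a closed manifold of positive dimension. By Theorem \ref{main}, the product almost CR structure of $X\times N$ is homotopic to a Levi-flat one. Take for $X$ the connected sum of three copies of $\mathbb P^2$, which is almost complex but not complex. Then the projection $X\times\Sp^1\to\Sp^1$ is not a proper CR submersion in the sense of \cite{Me3} for any structure. Yet its vertical plane field is homotopic to a foliation by complex surfaces.

\subsection{Higher codimension}
Let $M$ be closed with $TM\simeq E\oplus\R^q$, where $E$ is a complex bundle and $q\geq2$. By Theorem \ref{thurston}, applied with a constant map $t$, the plane field $E$ is homotopic to a foliation. So $M$ has a foliation by complex manifolds with tangent bundle isomorphic to $E$, whatever the Chern classes of $E$. For instance, a closed parallelizable manifold has foliations by complex manifolds of every complex dimension $n$ with $2n<\dim M$. Likewise, on a closed regular Poisson manifold of corank at least two, the symplectic foliation with a compatible almost complex structure is homotopic to a Levi-flat CR structure.

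\end{document}
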